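\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{THM}{Theorem}

\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{{\mathrm{poly}}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\Refresh}{\mathrm{Ref}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}

\title{Affine extractors over small fields with nearly optimal error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $k\ge\log^C n$ we give an explicit extractor for $k$-dimensional affine subspaces of $\F_2^n$ with $(1-o(1))k$ output bits and error $2^{-k/\log^C n}$. Up to the polylogarithmic factor, these are the parameters of a random function. The construction extends to all fields of small characteristic.
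\end{abstract}

\section{Introduction}

Write $X_V$ for a uniformly random point of an affine subspace $V\subset\F_q^n$. A map $E:\F_q^n\to\F_q^m$ is an {\em affine extractor} for dimension $k$ with error $\eps$ if $E(X_V)$ is within statistical distance $\eps$ of uniform whenever $\dim V=k$. It is {\em explicit} if it can be evaluated deterministically in time $\poly(n,\log q)$.

Over any field, a random map achieves $m$ close to $k$ and $\eps=q^{-\Omega(k)}$ once $k$ exceeds a constant multiple of $\log n$. For $k<n$ no map has error smaller than $\Omega(q^{-k/2})$ (see \cite[Remark 1.3]{Cha26}). The central problem, stated in this form by Bourgain, Dvir and Leeman \cite{BDL16}, is to reach these parameters explicitly.

Over large fields the problem is now solved. Gabizon and Raz \cite{GR08} obtained error $q^{-\Omega(1)}$ for $q\ge n^{O(1)}$. Error $q^{-\Omega(k)}$ was obtained in \cite{BDL16} for typical primes $q\ge n^{C\log\log n}$, in \cite{GVJZ23} for all primes of that size, and by Chattopadhyay \cite{Cha26} for all fields with $q\ge n^{O(1)}$. These proofs use exponential sum estimates for polynomials of degree at least $n$, which say nothing when $q<n$.

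Much less is known over small fields. Over $\F_2$, Bourgain \cite{Bou07} achieved error $2^{-\Omega(k)}$ for $k=\Omega(n)$, and slightly sublinear $k$ was handled in \cite{Yeh11,Li11,LZ24}. Li reached polylogarithmic $k$ with error $n^{-\Omega(1)}$ \cite{Li16}, and $k=O(\log n)$ with constant error \cite{Li23}. Recently Doron and Goodman \cite{DG26} obtained error $2^{-n^{\Omega(1)}}$ for $k=n^{4/5+\alpha}$. As noted in \cite{Cha26}, even error $n^{-\omega(1)}$ was open for $k=n^{o(1)}$.

We match the random construction in small characteristic, in dimension, output length and error simultaneously, up to a polylogarithmic factor. Logarithms are to base $2$.

\begin{THM}\label{THM-main}
There is an absolute constant $C$ with the following property. Let $q=p^f$ with $p$ prime, let $n\ge2$, and put $\lambda=p\log(fn)$. Let $\lambda^C\le k\le n$ and $m=\lfloor(1-1/\lambda)k\rfloor$. Then there is an explicit affine extractor $E:\F_q^n\to\F_q^m$ for dimension $k$ with error at most $q^{-k/\lambda^C}$.
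\end{THM}

Thus, over $\F_2$, dimension $\log(1/\eps)\cdot\log^{O(1)}n$ suffices for error $\eps\le1/2$, and the dependence on $\eps$ is optimal. Together with \cite{Cha26}, the theorem covers all fields of characteristic $\log^{O(1)}n$. We do not remove the factor $\lambda^C$, and the theorem weakens as $p$ grows. In particular, error $2^{-\Omega(k)}$ for all $k\ge C\log n$ remains open.

The construction starts with polynomially many linear maps, most of which have large rank on $V$. It uses the input to run $r=k/\lambda^{O(1)}$ elections among them, by Feige's lightest bin rule \cite{Fei99} (first used for extractors by Li \cite{Li13}). There are two difficulties.

The first is that all the elections use the same input, yet we need failure probability $2^{-r}$. The votes are produced by a variant of the correlation breakers with advice of \cite{Coh16,CGL16,Li16,CL16}. The usual analysis separates one output from all the others, and would need dimension at least quadratic in $r$. Our main new step is an analysis that follows only the joint rank of all the outputs and needs dimension linear in $r$. It applies to unions of two independent families, which is enough for a second moment argument.

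The second difficulty is that the outcome of the elections depends on the input. We show that, outside an exponentially small set, it is constant on each of a small number of varieties of low degree. The correlation bound of Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV26} then lets us extract on each variety.

Section~\ref{sec-construction} defines a map $F_r$ with short output from three ingredients, and Section~\ref{sec-analysis} bounds its bias. The ingredients are built in Section~\ref{sec-explicit}. Section~\ref{sec-final} lengthens the output and proves Theorem~\ref{THM-main}.

\section{The construction}\label{sec-construction}

Until Section~\ref{sec-final} we work over $\F=\F_p$, with $p\le n$ and $n$ larger than an absolute constant. We put $\lambda=p\log n$ and $\psi(a)=e^{2\pi ia/p}$. All implied constants are absolute.

A {\em string} of length $|Y|=\ell$ is a linear map $Y:\F^n\to\F^\ell$. A list of strings is identified with its concatenation. For an affine subspace $V$ with direction space $\vec V$, let $\rk_V(Y)$ be the rank of $Y$ on $\vec V$, and let $\rk_V(Y\mid W)$ be its rank on $\vec V\cap\ker W$. Thus
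\[ \rk_V(W,Y)=\rk_V(W)+\rk_V(Y\mid W). \]
We say that $Y$ is {\em full} on $V$ if $\rk_V(Y)=|Y|$, that is, if $YX_V$ is uniform.

A {\em procedure} is a deterministic algorithm that accesses $x\in\F^n$ only through adaptive queries to linear forms. It {\em reads} a string $Y$ by querying all the coordinates of $Yx$. It may also compute the matrix of a string without reading it. The points of $V$ that give the same answers form an affine subspace, called a {\em leaf}, whose codimension in $V$ is at most the number of queries. Given its leaf $V'$, the point $X_V$ is uniform on $V'$. Unless stated otherwise, probabilities are over $x=X_V$.

\paragraph{The ingredients.} The next three lemmas are proved in Section~\ref{sec-explicit}. Let $g\ge4$ be the least power of two with $p^g\ge64n^4$, and put $M=p^g$. Then $M=n^{O(1)}$.

\begin{lem}\label{lem-A}
For every power of two $s$ with $g\le s\le n$ there are explicit strings $A^s_1,\ldots,A^s_M$ of length $s$ with the following property. If $\dim V\ge s$, then $\rk_V(A_u^s)\ge s/2$ for at least $3M/4$ values of $u$.
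\end{lem}

The second ingredient exchanges a string of noticeable rank for a full one.

\begin{lem}\label{lem-ref}
There is an absolute integer constant $c\ge1$ for which the following holds. Let $1/\theta\ge\lambda$ and $\ell\ge\theta^{-c}$ be powers of two, let $b\le\ell/\theta$, and assume $\ell,b\le n$. There is an explicit procedure that, given a string $Y$ of length $\ell$, reads $Y$, makes at most $\theta^2\ell$ extra queries, and returns a string $Z=\Refresh_b(Y)$ of length $b$ without reading it. If $\rk_V(Y)\ge\theta\ell$, and $W$ is any string with $\dim V\ge|W|+b+4\ell$, then with probability at least $1-2^{-\theta^c\ell}$ the resulting leaf $V'$ satisfies $\rk_{V'}(Z\mid W)=b$.
\end{lem}

The third is a function that is uncorrelated with polynomials of low degree.

\begin{lem}\label{lem-hard}
Let $D,d\ge1$ be integers and let $\ell\ge2000(pD)^2d\log(4d)$. There is an explicit $H:\F^\ell\to\{0,1\}^d$ such that, for all non-zero $\xi\in\{0,1\}^d$ and all polynomials $P$ of degree at most $D$,
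\[ \Bigl|\E_{y\in\F^\ell}\,\psi(P(y))(-1)^{\xi\cdot H(y)}\Bigr|\le p\,2^{-d}. \]
\end{lem}

Finally, for even $a$ and $b\le a/2$, let $\IP_b:\F^a\to\F^b$ multiply the two halves of its input in $\F_{p^{a/2}}$ and keep the first $b$ coordinates.

\paragraph{The parameters.} Put
\[ B=M/p^3,\qquad w=\lceil2\log M\rceil,\qquad K=p^3w,\qquad J=\lceil\log(nwM)\rceil. \]
Let $1/\theta$ be the least power of two that is at least $\max\{\lambda,4K,400J^2\}$, and let $s=\theta^{-c-4}$. The numbers $w,K,J,1/\theta,s$ are all $\lambda^{O(1)}$. Choose sufficiently large absolute constants $C_1,C_2,C_3$, in this order. Let $D=\lceil\lambda^{C_1}\rceil$, and let $s'$ be the least power of two above $\lambda^{C_2}$. Given an integer $1\le r\le n/\lambda^{C_3}$, let $\ell_0$ be the least power of two that is at least $rKs'$. We take $C_2$ so large that
\begin{equation}\label{eq-ell}
\theta^c\ell_0\ge2Dr
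\end{equation}
and that Lemma~\ref{lem-hard} supplies a map $H:\F^{\ell_0}\to\{0,1\}^{2Dr}$ for degree $D$.

\paragraph{The map $F_r:\F^n\to\{0,1\}^r$.} A {\em player} is a triple $v=(j,i,u)\in[r]\times[w]\times[M]$. This player takes part in {\em election} $j$, and its {\em initial string} is $A_u^s$. We give the players distinct $J$-bit labels. The $B$ elements of $\F^{g-3}$, in lexicographic order, are called {\em bins}.

\begin{enumerate}
\item {\em Voting.} Each player $v$ holds a string $Y_v$ of length $s$. It begins by setting $Y_v=\Refresh_s(A_u^s)$. It then performs stages $t=1,\ldots,J$, each of which has two steps:
\begin{enumerate}
\item replace $Y_v$ by $\Refresh_s(Y_v)$;
\item if bit $t$ of its label is $1$, replace $Y_v$ by $\Refresh_s(\bar Y_v)$, where $\bar Y_v$ consists of the first $\theta s$ coordinates of $Y_v$.
\end{enumerate}
It then votes for the bin $h_v(x)=\IP_{g-3}(Y_vx)$. In all, it makes at most $(4J+3)s$ queries.

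\item {\em Electing.} Election $j$ has $wM=KB$ players, so some bin gets at most $K$ of their votes. Let $z_j$ be the first such bin. The players of election $j$ who vote for $z_j$ form its {\em committee}.

\item {\em Extracting.} The {\em elected string} $Y$ is the concatenation of the strings $A_u^{s'}$ over all members $(j,i,u)$ of all committees, padded with zeros to length $\ell_0$. Let $Z=\Refresh_{\ell_0}(Y)$. The value $F_r(x)$ consists of the first $r$ bits of $H(Zx)$.
\end{enumerate}

\section{The analysis}\label{sec-analysis}

This section proves that every parity of the output of $F_r$ has exponentially small bias.

\begin{thm}\label{thm-analysis}
Let $V\subset\F^n$ be an affine subspace with $\dim V\ge r\lambda^{C_3}$. Then, for every non-zero $\xi\in\{0,1\}^r$,
\[ \bigl|\E(-1)^{\xi\cdot F_r(X_V)}\bigr|\le3\cdot2^{-r}. \]
\end{thm}

\subsection{Preliminaries}

Strings $Y_1,Y_2,\ldots$ of length $\ell$ form an {\em $\alpha$-chain} on $V$ if $\rk_V(Y_i\mid Y_1,\ldots,Y_{i-1})\ge\alpha\ell$ for all $i$. A subsequence of an $\alpha$-chain is again an $\alpha$-chain. Order any family of at most $N$ strings of joint rank $R$, and discard those whose rank given their predecessors is below $\alpha\ell$. What remains is an $\alpha$-chain of size at least
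\begin{equation}\label{eq-chain}
R/\ell-\alpha N.
\end{equation}

We use the standard bound for the inner product on large subspaces.

\begin{lem}\label{lem-IP}
If $\xi_1,\ldots,\xi_N\in\F^b$ are non-zero and $U\subset(\F^a)^N$ is an affine subspace, then
\[ \Bigl|\E_{y\in U}\,\psi\Bigl(\sum_i\xi_i\cdot\IP_b(y_i)\Bigr)\Bigr|\le p^{aN/2-\dim U}. \]
\end{lem}
\begin{proof}
The argument of $\psi$ is a non-degenerate bilinear form between the first halves and the second halves. Hence every Fourier coefficient of this function on $\F^{aN}$ has modulus $p^{-aN/2}$. The average over $U$ is a sum of $p^{aN-\dim U}$ such coefficients, each multiplied by a root of unity.
\end{proof}

The next lemma shows that if some partition of the players has a large linear dependence across it, then so does one of the $J$ partitions given by the label bits. It is in the spirit of results on almost invariant subspaces, such as \cite{KP21}.

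\begin{lem}\label{lem-split}
Let $(Y_v)_{v\in S}$ be strings with distinct $J$-bit labels, and let $S_t$ be the set of $v$ whose label has bit $t$ equal to $1$. For $T\subset S$ put $\rho(T)=\rk_V((Y_v)_{v\in T})$ and $\kappa(T)=\rho(T)+\rho(S\setminus T)-\rho(S)$. Then, for every $T\subset S$,
\[ \kappa(T)\le2\sum_{t=1}^J\kappa(S_t). \]
\end{lem}
\begin{proof}
Let $U$ be the image of $\vec V$ under $(Y_v)_{v\in S}$. Its vectors have one block for each $v$. Extend scalars to the rational function field $\F(\tau)$, and let $G_t$ multiply the blocks in $S_t$ by $\tau^{2^{t-1}}$. The vectors of $U$ supported on $S_t$ and those supported on $S\setminus S_t$ together span a subspace of codimension $\kappa(S_t)$ in $U$. This subspace is preserved by $G_t$. So $U\cap G_tU$ has codimension at most $\kappa(S_t)$ in $U$.

On subspaces of a given dimension, the codimension of the intersection is a metric that is invariant under invertible linear maps. Put $G=G_1\cdots G_J$ and $\sigma=\sum_t\kappa(S_t)$. The triangle inequality gives $\dim(U\cap GU)\ge\dim U-\sigma$. Note that $G$ multiplies different blocks by different powers of $\tau$.

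For a subspace over $\F(\tau)$, take those of its vectors that have no pole at $0$ and evaluate them at $\tau=0$. This operation preserves inclusions and gives an $\F$-space of the same dimension, because a saturated submodule of a finite free module over a discrete valuation ring is a direct summand. It sends $U$ to $U$. Let $U_0$ be its value on $GU$. Then $\dim(U\cap U_0)\ge\dim U-\sigma$.

Order the blocks by increasing power of $\tau$. Let $U_v$ be the space of $v$-blocks of those vectors of $U$ that vanish on all earlier blocks. Applying $G$ to such a vector and dividing by the power of $\tau$ attached to $v$ shows that $U_0\supset\bigoplus_vU_v$. Both spaces have dimension $\dim U$, so they are equal. Therefore $\rho(T)\le\sum_{v\in T}\dim U_v+\sigma$. Adding the same inequality for $S\setminus T$ proves the lemma.
\end{proof}

\subsection{Refreshing many strings}

\begin{lem}\label{lem-parallel}
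Let $\theta,\ell,b$ be as in Lemma~\ref{lem-ref}. Let $(Y_v)_{v\in S}$ be at most $N$ strings of length $\ell$, and let $W$ be a string with $\ker W\subset\ker Y_v$ for all $v$. Assume that $\dim V\ge|W|+(b+4\ell)N$ and that $A\subset S$ indexes a $2\theta$-chain on $V$. Compute $Z_v=\Refresh_b(Y_v)$ for all $v\in S$, and let $V'$ be the resulting leaf. Except with probability $(2^{1-\theta^{c+1}\ell})^N$, there is a set $I\subset A$ with
\[ |I|\ge|A|-2\theta N,\qquad \rk_{V'}\bigl((Z_v)_{v\in I}\mid W\bigr)\ge b|I|-\theta^2\ell N. \]
\end{lem}
\begin{proof}
The order of the calls affects neither $V'$ nor the strings $Z_v$. We make the calls in $A$ first, in the order of the chain. Say that $v\in A$ is {\em eligible} if $Y_v$ has rank at least $\theta\ell$ on the current leaf when its turn comes.

Let $Q$ list all the extra queries of the run, so that $|Q|\le\theta^2\ell N$. Let $Y_{<v}$ list the predecessors of $Y_v$ in the chain. The differences
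\[ \rk_V(Y_v\mid Y_{<v})-\rk_V(Y_v\mid Y_{<v},Q),\qquad v\in A, \]
are non-negative and sum to at most $|Q|$. The difference exceeds $\theta\ell$ when $v$ is not eligible. So at most $\theta N$ members of $A$ are not eligible.

An eligible $v$ {\em succeeds} if, on the leaf reached by its call, $Z_v$ has rank $b$ given $W$ and all previously returned strings. Otherwise it {\em fails}. By Lemma~\ref{lem-ref}, the probability of failing, given any history, is at most $2^{-\theta^c\ell}$. A union bound over subsets of $A$ shows that more than $\theta N$ failures occur with probability at most $2^N2^{-\theta^{c+1}\ell N}$.

Let $I$ be the set of successes. By the chain rule, $(Z_v)_{v\in I}$ is full on $\vec V\cap\ker W$. The subspace $\vec{V'}\cap\ker W$ has codimension at most $|Q|$ in this space.
\end{proof}

From now until the end of the section, $V$ is as in Theorem~\ref{thm-analysis}. Call a set of players {\em independent} if their initial strings, in some order, form a $\frac12$-chain on $V$.

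\begin{lem}\label{lem-votes}
Let $S$ be a set of $N\le2rw$ players that is a union of two independent sets, and let $\xi_v\in\F^{g-3}$ be non-zero for each $v\in S$. Then
\[ \Bigl|\E\,\psi\Bigl(\sum_{v\in S}\xi_v\cdot h_v(X_V)\Bigr)\Bigr|\le M^{-2N}. \]
\end{lem}
\begin{proof}
We may assume $N\ge1$. Run only the players in $S$, with all of them finishing each step before the next begins. At any moment, let $\rho(A)$ be the joint rank, on the current leaf, of the current strings of the players in $A$. For large $C_3$ we have $\dim V\ge(4J+9)sN$. So every leaf has dimension at least $6sN$, which is enough for each use of Lemma~\ref{lem-parallel} below. In each use, $W$ lists all the current strings. The failure probability of each use is at most $\eta^N$, where $\eta=2^{1-\theta^{c+2}s}=2^{1-1/\theta^2}$.

\begin{claim}\label{cla-stage}
Fix a leaf at the start of stage $t$ and a set $A\subset S$. Put $A_1=A\cap S_t$ and $A_0=A\setminus S_t$. Let $\rho$ and $\rho'$ be the rank functions before and after the stage. Except with probability $3\eta^N$,
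\[ \rho'(A)\ge\rho(A_0)+\rho(A_1)-20\theta sN. \]
In particular, $\rho'(A)\ge\rho(A)-20\theta sN$.
\end{claim}
\begin{proof}
By (\ref{eq-chain}), each $A_e$ with $e\in\{0,1\}$ contains a $2\theta$-chain of size at least $\rho(A_e)/s-2\theta N$. Apply Lemma~\ref{lem-parallel} to step (a), once for each of these chains. We get sets $I_e\subset A_e$ with $|I_e|\ge\rho(A_e)/s-4\theta N$, such that the new strings of $I_e$ have joint rank at least $s|I_e|-\theta^2sN$.

The prefixes $\bar Y_v$ with $v\in I_1$ then have joint rank at least $\theta s(|I_1|-\theta N)$. By (\ref{eq-chain}) they contain a $2\theta$-chain of size at least $|I_1|-3\theta N$. Apply Lemma~\ref{lem-parallel} to step (b). After this step, the strings of $I_1$ have joint rank at least $s|I_1|-6\theta sN$, even given all the strings held just before the step.

Those earlier strings include the strings of $I_0$, which step (b) leaves unchanged. The step makes at most $2\theta sN$ queries, so the strings of $I_0$ still have rank at least $s|I_0|-3\theta sN$. The chain rule now gives
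\[ \rho'(A)\ge s|I_0|+s|I_1|-9\theta sN\ge\rho(A_0)+\rho(A_1)-17\theta sN. \qedhere \]
\end{proof}

Partition $S$ into independent sets $T$ and $T'$. Apply Lemma~\ref{lem-parallel} twice to the initial calls of $\Refresh_s$. Except with probability $2\eta^N$, just before stage $1$ we have
\[ \Sigma:=\rho(T)+\rho(T')\ge(1-6\theta)sN. \]
Fix such a leaf. Since $\rho(S)\ge\Sigma/2$, Lemma~\ref{lem-split} gives an index $t$ with
\[ \rho(S_t)+\rho(S\setminus S_t)\ge\rho(S)+\frac{\Sigma-\rho(S)}{2J}\ge\Bigl(\frac12+\frac1{4J}\Bigr)\Sigma. \]
In each stage before $t$, apply the claim to $S_t$ and to $S\setminus S_t$ separately. In stage $t$, apply it to $S$, which adds these two ranks. In each later stage apply it to $S$ again. Except with total probability $(6J+2)\eta^N$, the final strings have joint rank at least
\[ \Bigl(\frac12+\frac1{4J}-46J\theta\Bigr)sN\ge\Bigl(\frac12+\frac1{8J}\Bigr)sN. \]
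By Lemma~\ref{lem-IP}, the average we want is at most $(6J+2)\eta^N+p^{-sN/(8J)}$ in modulus. This is at most $M^{-2N}$, because $M\le2^J$ and $s\ge1/\theta\ge400J^2$.
\end{proof}

\subsection{The rank of the elected string}

The next proof bounds an indicator function by a square, as in Selberg's sieve. The weights are supported on independent sets, so the square involves only unions of two such sets.

\begin{lem}\label{lem-hit}
Fix $U\subset[M]$ with $|U|\ge3M/4$, and fix bins $z_1,\ldots,z_r$. The probability that $h_{(j,i,u)}(X_V)\ne z_j$ for all $j\in[r]$, $i\in[w]$ and $u\in U$ is at most $2^{-rw}$.
\end{lem}
\begin{proof}
Order the $rw$ pairs $e=(j,i)$, and choose indices $u_e$ one at a time. Each $u_e$ is uniform among those $u\in U$ for which $A_u^s$ extends the $\frac12$-chain on $V$ chosen so far. By Lemma~\ref{lem-A} there are always at least $M/2$ choices. For $e=(j,i)$ define
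\[ \phi_{e,u}(x)=1-B\cdot{\bf1}[h_{(j,i,u)}(x)=z_j],\qquad \Phi(x)=\E_{(u_e)}\prod_e\phi_{e,u_e}(x). \]
On the event in the lemma we have $\Phi=1$. So it suffices to bound $\E\,\Phi(X_V)^2$.

Let $(u_e)$ and $(u'_e)$ be two independent runs of the above process, and let $G=\{e:u_e=u_e'\}$. Each $\phi_{e,u}$ is a sum of $B-1$ non-trivial characters of one vote, with coefficients of modulus $1$. Also $\phi_{e,u}^2=(B-1)-(B-2)\phi_{e,u}$. Expand $\prod_e\phi_{e,u_e}\phi_{e,u'_e}$ in this way. In every term, the players that carry a non-trivial character form a union of two independent sets. By Lemma~\ref{lem-votes},
\[ \Bigl|\E_x\prod_e\phi_{e,u_e}(x)\phi_{e,u_e'}(x)\Bigr|\le\Bigl(B-1+\frac{B^2}{M^2}\Bigr)^{|G|}\Bigl(\frac{B^2}{M^4}\Bigr)^{rw-|G|}\le B^{|G|}4^{-(rw-|G|)}. \]
The two runs agree on a given set $G$ with probability at most $(2/M)^{|G|}$. Summing over $G$ gives $\E\,\Phi(X_V)^2\le(2B/M+1/4)^{rw}\le2^{-rw}$.
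\end{proof}

\begin{lem}\label{lem-elect}
Except with probability $2^{-r}$, the elected string $Y$ satisfies $\rk_V(Y)\ge\theta\ell_0$.
\end{lem}
\begin{proof}
Greedily build a $\frac12$-chain on $V$ from the strings $A_u^{s'}$ of the committee members. If it reaches size $r$, then $\rk_V(Y)\ge rs'/2\ge\ell_0/(4K)\ge\theta\ell_0$.

Otherwise it stops at one of at most $M^r$ shorter chains. Let $U$ be the set of all $u\in[M]$ such that $A_u^{s'}$ extends that chain. Then $|U|\ge3M/4$ by Lemma~\ref{lem-A}, and no player $(j,i,u)$ with $u\in U$ voted for $z_j$. Apply Lemma~\ref{lem-hit} with a union bound over the chain and the bins. The total probability is at most $M^rB^r2^{-rw}\le2^{-r}$.
\end{proof}

\subsection{Partitioning into varieties}

We cannot simply condition on the elected string, since the resulting source is no longer affine. We use the following decomposition instead.

\begin{lem}\label{lem-cells}
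There are at most $2^{Dr}$ disjoint subsets of $V$, called cells, that cover all but a $2^{-r}$ fraction of $V$ and have the following properties. The elected string is the same at all points of a cell. Each cell is the common zero set in $V$ of some polynomials of degree at most $D$.
\end{lem}
\begin{proof}
The function ${\bf1}[h_v(x)=z]$ is a sum of indicators of leaves. So it is a polynomial of degree at most $p(4J+3)s$. Call a pair $(j,z)$ {\em heavy} at $x$ if more than $K$ players of election $j$ vote for $z$. This condition is the OR of $N_0=\binom{wM}{K+1}$ products, each of $K+1$ such indicators.

We use the probabilistic polynomial for OR from \cite{ABFR94}. For each $i=1,\ldots,\lceil\log N_0\rceil+1$, draw $8\lceil\log(8B)\rceil$ random subfamilies of these products, keeping each product independently with probability $2^{-i}$. Let $P_{j,z}$ be the product, over all the subfamilies, of $1$ minus the sum of the subfamily. Its degree is $\lambda^{O(1)}$, and so is at most $D$ if $C_1$ is large.

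If $(j,z)$ is not heavy at $x$, then $P_{j,z}(x)=1$. If it is heavy, let $N_1\ge1$ be the number of products equal to $1$, and choose $i$ with $1/4<N_12^{-i}\le1/2$. A subfamily drawn for this $i$ contains exactly one such product with probability at least $1/8$. So $P_{j,z}(x)=0$ except with probability $1/(8B)$.

Call $(j,z)$ an {\em error} at $x$ if it is heavy and $P_{j,z}(x)\ne0$. Draw the polynomials independently. A given $x$ then has at least $r$ errors with probability at most $\binom{rB}{r}(8B)^{-r}\le2^{-r}$. Fix the polynomials so that this happens for at most a $2^{-r}$ fraction of $V$.

The {\em record} of a point $x$ consists of the following data:
\begin{enumerate}
\item the bins $z_j$ and the committees;
\item the list of errors $(j,z)$ with $z<z_j$;
\item for each listed error, the value $P_{j,z}(x)$ and the first $K+1$ players of election $j$ who vote for $z$.
\end{enumerate}
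A cell is the set of all points of $V$ with a given record, provided that this record occurs and lists at most $r$ errors. The number of cells is $2^{O(rK\log n)}\le2^{Dr}$.

A cell is cut out by equations of three kinds. Those of the first kind fix ${\bf1}[h_v=z_j]$ for every $j$ and every player $v$ of election $j$. Those of the second kind say that $P_{j,z}=0$ for each unlisted pair with $z<z_j$. Those of the third kind fix, for each listed pair, the value of $P_{j,z}$ and the values ${\bf1}[h_v=z]$ for all players of election $j$ up to the last one recorded. Points with the given record satisfy these equations. Conversely, the equations force every pair with $z<z_j$ to be heavy, and then they determine the whole record. All of them have degree at most $D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-analysis}}

Call a cell {\em good} if its elected string has rank at least $\theta\ell_0$ on $V$. By Lemmas~\ref{lem-elect} and~\ref{lem-cells}, the good cells cover all but a $2\cdot2^{-r}$ fraction of $V$.

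Fix a good cell $\Omega$, with elected string $Y$. For every $x\in V$, run step 3 of the construction with this fixed $Y$, and call the result $F^Y(x)$. Then $F_r=F^Y$ on $\Omega$. The indicator of $\Omega$ on $V$ is the average of $\psi(P)$ over all linear combinations $P$ of its defining polynomials. Hence
\[ \bigl|\E\,{\bf1}_\Omega(X_V)(-1)^{\xi\cdot F_r(X_V)}\bigr|\le\max_{\deg P\le D}\bigl|\E\,\psi(P(X_V))(-1)^{\xi\cdot F^Y(X_V)}\bigr|. \]
By Lemma~\ref{lem-ref} and (\ref{eq-ell}), the string $Z=\Refresh_{\ell_0}(Y)$ is full on its leaf except with probability $2^{-2Dr}$. Partition such a leaf into affine subspaces that $Z$ maps bijectively onto $\F^{\ell_0}$. On each of them, $P(x)$ is a polynomial of degree at most $D$ in $Zx$, and Lemma~\ref{lem-hard} applies. So the right-hand side is at most $(p+1)2^{-2Dr}$. Summing over the good cells,
\[ \bigl|\E(-1)^{\xi\cdot F_r(X_V)}\bigr|\le2\cdot2^{-r}+(p+1)2^{-Dr}\le3\cdot2^{-r}. \]
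This proves Theorem~\ref{thm-analysis}. \qed

\section{Explicitness of $F_r$}\label{sec-explicit}

There are $n^{O(1)}$ players and bins, so $F_r$ is explicit once its ingredients are. We now prove Lemmas~\ref{lem-A}, \ref{lem-ref} and~\ref{lem-hard}. Since $p\le n$, all the fields and irreducible polynomials that we need can be found deterministically in time $\poly(n)$ \cite{Sho90}.

\subsection{Seeded linear maps}

\begin{thm}[Guruswami, Umans and Vadhan \cite{GUV09}]\label{thm-GUV}
Let $\Pi$ be an irreducible polynomial of degree $n$ over $\F_Q$, and let $h,t$ be positive integers. For a polynomial $x$ of degree less than $n$, put $x_i=x^{h^i}\bmod\Pi$ and $\Gamma_\alpha(x)=(x_0(\alpha),\ldots,x_{t-1}(\alpha))$. Then every set $U$ of at most $h^t$ such polynomials satisfies
\[ \sum_{\alpha\in\F_Q}|\Gamma_\alpha(U)|\ge(Q-nht)|U|. \]
\end{thm}

Regard $x\in\F^n$ as a polynomial. If $Q$ and $h$ are powers of $p$, then $\Gamma_\alpha$ is $\F$-linear, as observed in \cite{Che10}. A linear map that is not injective on a subspace $U$ has image of size at most $|U|/2$. So
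\begin{equation}\label{eq-GUV}
\#\{\alpha:\Gamma_\alpha\text{ is not injective on }U\}\le2nht\quad\text{for every subspace $U$ with $|U|\le h^t$.}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem-A}]
Use the maps $\Gamma_\alpha$ with $Q=M$, $h=\sqrt M$ and $t=s/g$. Apply (\ref{eq-GUV}) to a subspace of $\vec V$ of dimension $s/2$. There are at most $2n^2\sqrt M\le M/4$ exceptions.
\end{proof}

Following the usual method for block sources, we next hash all the coordinates of $\Gamma_\alpha$ with one common seed.

\begin{lem}\label{lem-seeded}
Let $a\ge8$ be a power of two, let $a,b\le n$, and put $R=\max\{1,b/a\}$. There are explicit strings $L^b_y$ of length $b$, indexed by $y\in\F^a$, with the following property. If $\dim V\ge a+b$, and $y$ is uniform on an affine subspace of $\F^a$ of dimension at least $0.9a$, then
\[ \Pr_y[L_y^b\text{ is not full on }V]\le n^3\,2^{-a/(30R)^2}. \]
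\end{lem}
\begin{proof}
Put
\[ d=a/8,\qquad t=\lceil b/d\rceil+1,\qquad \sigma=\Bigl\lfloor\frac{d}{t(t+1)}\Bigr\rfloor,\qquad d'=d-(t+1)\sigma. \]
Then $td'\ge b$ and $td\le a+b$. Let $Q=p^d$ and $h=p^{d-\sigma}$, and let $\pi:\F_Q\to\F^{d'}$ be a coordinate projection. Read $\IP_{2d}(y)$ as a pair $(\alpha,\beta)\in\F_Q^2$. To compute $L_y^bx$, apply $z\mapsto\pi(\beta z)$ to each of the $t$ entries of $\Gamma_\alpha(x)$, and keep the first $b$ symbols.

Suppose first that $(\alpha,\beta)$ is uniform. Apply (\ref{eq-GUV}) to a subspace of $\vec V$ of dimension $t(d-\sigma)$. Except with probability $2ntp^{-\sigma}$, the $\F$-space $\Gamma_\alpha(\vec V)$ has codimension at most $t\sigma$ in $\F_Q^t$. Its intersection $U_i$ with the $i$-th axis then has codimension at most $t\sigma$ in $\F_Q$.

A non-zero linear form on $\F^{d'}$, composed with $\pi$, has the form $\Tr(\zeta z)$ with $\zeta\ne0$. It vanishes on $\beta U_i$ only if $\zeta\beta\in U_i^\perp$, which has probability at most $p^{t\sigma-d}$. Hence $\pi(\beta U_i)=\F^{d'}$ except with probability $p^{d'+t\sigma-d}=p^{-\sigma}$. If this holds for all $i$, then $L_y^b$ is full on $V$.

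For the actual distribution of $y$, Lemma~\ref{lem-IP} and Fourier inversion show that each pair $(\alpha,\beta)$ has probability at most $Q^{-2}+p^{-0.4a}\le2Q^{-2}$. So the failure probability is at most $2(2n+1)t\,2^{-\sigma}$. The stated bound follows from $t\le\min\{n+1,10R\}$, which gives $\sigma\ge a/(30R)^2-1$.
\end{proof}

\subsection{The refreshing procedure}

\begin{thm}[Bourgain and Yehudayoff \cite{BY13}]\label{thm-BY}
There are absolute constants $d$ and $\delta>0$ and, for every $h$, explicit $h\times h$ zero-one matrices $T_1,\ldots,T_d$ with the following property. Over any field, every subspace $U$ of dimension at most $h/2$ satisfies $\dim\sum_iT_iU\ge(1+\delta)\dim U$.
\end{thm}

Add the identity and the transposes to this list. After decreasing $\delta$, the conclusion then holds whenever $\dim U\le0.95h$. Indeed, suppose $\dim U>h/2$ and put $U'=U+\sum_iT_i^{\top}U$. Then $T_i(U'^\perp)\subset U^\perp$ for all $i$, so $(1+\delta)(h-\dim U')\le h-\dim U$.

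The following use of dimension expanders is due to Li and Zhong \cite{LZ24}. We include the proof.

\begin{lem}\label{lem-somewhere}
Let $\theta\le1/2$. There is a power of two $P=\theta^{-O(1)}$ such that, for every power of two $\ell\ge P$, there are explicit linear maps $\pi_1,\ldots,\pi_P:\F^\ell\to\F^{\ell'}$ as follows. The length $\ell'$ is a power of two between $\ell/P$ and $\ell$, and every subspace $U$ with $\dim U\ge\theta\ell$ has $\dim\pi_i(U)\ge0.9\ell'$ for some $i$.
\end{lem}
\begin{proof}
Let $U\subset\F^h\times\F^h$ have dimension at least $2\alpha h$, where $0<\alpha\le0.9$. We claim that one of the maps $y_1$, $y_2$, $y_1+T_iy_2$ has rank more than $(1+\gamma)\alpha h$ on $U$, where $\gamma>0$ is a small absolute constant.

Suppose not. The spaces $U_1=\{y:(y,0)\in U\}$ and $U_2=\{y:(0,y)\in U\}$ then have dimension between $(1-\gamma)\alpha h$ and $(1+\gamma)\alpha h$. Also $\dim(U_1+T_iU_2)\le(1+\gamma)\alpha h$, so each $T_iU_2$ adds at most $2\gamma\alpha h$ dimensions to $U_1$. Hence
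\[ (1+\delta)(1-\gamma)\alpha h\le\dim\sum_iT_iU_2\le(1+\gamma+2d\gamma)\alpha h, \]
which is false for small $\gamma$.

Now take all compositions of $O(\log(1/\theta))$ such halving maps. Repeat some of them to make their number a power of two.
\end{proof}

We merge the resulting candidates in pairs, returning to the source at each level, as in Rao's extractor for somewhere random affine sources \cite{Rao09}. Each merge uses the look-ahead idea of \cite{DW09}.

\begin{proof}[Proof of Lemma~\ref{lem-ref}]
Take $P$ and the maps $\pi_i$ from Lemma~\ref{lem-somewhere}. Put $a=\theta^2\ell/(4P)$ and $a'=a/(16P)$. The procedure has three steps.
\begin{enumerate}
\item Read $y=Yx$, and form the $P$ strings $L^a_{\pi_i(y)}$.
\item While more than one string remains, group the strings in pairs. For each pair $(Y_1,Y_2)$, read the first $a'$ symbols $\bar y$ of $Y_2x$ and put $G=L^{a'}_{\bar y}$. Then read $Gx$ and $Y_1x$, and replace the pair by the string $L^a_{Y_1x}+L^a_{Gx}$.
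\item Read the value $y^*$ of the last string, and return $Z=L^b_{y^*}$.
\end{enumerate}
The number of extra queries is at most $(P-1)(a+2a')+a\le\theta^2\ell$.

We show that, after step 1 and after each level of step 2, some current string is full on the current leaf, unless a use of Lemma~\ref{lem-seeded} fails. All the subspaces to which we apply that lemma have codimension at most $|W|+2\ell$ in $\vec V$, so they are large enough.

After step 1 the leaf has direction $\vec V\cap\ker Y$, whatever the value of $y$. Some $\pi_i(y)$ is uniform on an affine subspace of dimension at least $0.9\ell'$. Lemma~\ref{lem-seeded} shows that the corresponding string is full on the leaf.

Now consider a level of step 2 that starts on a leaf $V_1$, and a pair $(Y_1,Y_2)$ that contains a full string. Let $G$ be the auxiliary string of this pair. Let $U_0\subset\vec V_1$ be the common kernel of all the current strings. Let $U_1\subset U_0$ be the subspace on which the auxiliary strings of all the pairs vanish as well. Then $U_1$ is determined by the prefixes $\bar y$ of all the pairs, and it lies in the direction space of the next leaf. There are two cases.

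Suppose $Y_1$ is full on $V_1$. Condition on the prefixes and on the values of the auxiliary strings, for all the pairs. These are at most $Pa'=a/16$ queries, so $Y_1x$ remains uniform on an affine subspace of dimension at least $0.9a$. The space $U_1\cap\ker L^a_{Gx}$ is now fixed. By Lemma~\ref{lem-seeded}, $L^a_{Y_1x}$ is full on it. The new string agrees with $L^a_{Y_1x}$ on this space, so it is full on the next leaf.

Suppose instead that $Y_2$ is full on $V_1$. Its prefix is uniform, so $G$ is full on $U_0$ by Lemma~\ref{lem-seeded}. Condition on the values of all the current strings. Then $Gx$ is uniform, and the space $U_1\cap\ker L^a_{Y_1x}$ is fixed. By Lemma~\ref{lem-seeded}, $L^a_{Gx}$ is full on this space. Again the new string is full on the next leaf.

In step 3, therefore, $y^*$ is uniform, and the space $\vec{V'}\cap\ker W$ is determined before $y^*$ is read. A last use of Lemma~\ref{lem-seeded} gives $\rk_{V'}(Z\mid W)=b$.

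We used that lemma at most $2\log P+2$ times. Each seed has length at least $a'=\theta^{O(1)}\ell$, and each output has length at most $\ell/\theta$. So each use fails with probability at most $n^32^{-\theta^{c'}\ell}$, for an absolute constant $c'$. Since $\log n\le1/\theta$, the total is at most $2^{O(1/\theta)-\theta^{c'}\ell}$. If $c$ is large enough and $\ell\ge\theta^{-c}$, then $a'\ge8$ and this total is at most $2^{-\theta^c\ell}$.
\end{proof}

\subsection{The function $H$}

\begin{thm}[Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV26}]\label{thm-corr}
Let $\mu$ be the XOR of $t$ majorities on disjoint blocks of $h$ bits, with $h$ odd. Let $P$ be a polynomial of degree at most $\Delta$, over any field, that takes only the values $0$ and $1$ on $\{0,1\}^{th}$. Then $|\E(-1)^{\mu+P}|\le(4\Delta/\sqrt h)^t$.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem-hard}]
Put $h=256(pD)^2+1$. From the input take $2d\lceil\log2d\rceil$ disjoint blocks of $3h$ symbols, and compute one bit from each block. If $p=2$, the bit is the majority of the first $h$ symbols. If $p$ is odd, give $1,\ldots,(p-1)/2$ the sign $0$ and their negatives the sign $1$. Call a block {\em usable} if it has at least $h$ non-zero symbols. Its bit is then the majority of the signs of the first $h$ of them. Any other block has bit $0$.

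Evaluate the polynomials of degree less than $d$ with binary coefficients at $2d$ points of the field of size $2^{\lceil\log2d\rceil}$. This gives a binary linear code of dimension $d$, distance at least $d$ and length $2d\lceil\log2d\rceil$. Let $H$ multiply the vector of block bits by the generator matrix of this code. Then $\xi\cdot H$ is the XOR of the bits of at least $d$ blocks.

For $p=2$ the lemma now follows directly from Theorem~\ref{thm-corr}. For odd $p$, condition on the unordered pair $\{y_i,-y_i\}$ for each $i$. This determines the number $t$ of usable blocks in the XOR, and the positions that feed their majorities. Fix all the other signs. The remaining signs are uniform bits, and $P$ is a polynomial of degree at most $D$ in them. Write $\psi(P)=\sum_{z\in\F}\psi(z)P_z$, where $P_z=1-(P-z)^{p-1}$. Each $P_z$ is Boolean, has degree at most $pD$, and equals $(1-(-1)^{P_z})/2$. Apply Theorem~\ref{thm-corr} to each $P_z$ and to the zero polynomial. It shows that the conditional average has modulus at most $p\,4^{-t}$.

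The blocks are independent, and by Chebyshev's inequality each is unusable with probability at most $1/4$. So $\E\,4^{-t}\le(1/4+1/4)^d=2^{-d}$.
\end{proof}

\section{Proof of Theorem~\ref{THM-main}}\label{sec-final}

Suppose first that $q=p$. For large $C$, the hypothesis $\lambda^C\le k\le n$ ensures that $p\le n$ and that $n$ is large. We use the output of $F_r$ as a seed for the same source, following \cite{GRS06,GR08}.

Let $r$ be the largest multiple of $4$ with $r\lambda^{C_3}\le k/\lambda$, and let $a$ be the largest power of two with $p^a\le2^{r/4}$. Both are at least $k/\lambda^{O(1)}$, and $a\le k-m$. Read the first $r/2$ bits of $F_r(x)$ as an integer, reduce it modulo $p^a$, and let $y(x)\in\F^a$ be its list of digits in base $p$. Define
\[ E(x)=L^m_{y(x)}\,x. \]

Let $V'$ be any affine subspace of dimension $k-m$. Since $k-m\ge r\lambda^{C_3}$, Theorem~\ref{thm-analysis} applies to it. By Fourier inversion, the first $r/2$ bits of $F_r(X_{V'})$ take each value with probability at least $2^{-r/2}-3\cdot2^{-r}$. Each residue modulo $p^a$ has at least $2^{r/2}p^{-a}-1$ preimages. Hence
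\begin{equation}\label{eq-seed}
\Pr[y(X_{V'})=y]\ge(1-4\cdot2^{-r/4})\,p^{-a}\qquad\text{for every }y\in\F^a.
\end{equation}

Now let $\dim V=k$. By Lemma~\ref{lem-seeded}, the string $L_y^m$ is full on $V$ for all but a fraction $\delta\le n^32^{-k/\lambda^{O(1)}}$ of the seeds $y$. For each such $y$ and each $z\in\F^m$, the set $\{x\in V:L_y^mx=z\}$ is an affine subspace of dimension $k-m$. Apply (\ref{eq-seed}) to it and sum over these $y$. We get
\[ \Pr[E(X_V)=z]\ge(1-\delta)(1-4\cdot2^{-r/4})\,p^{-m}\qquad\text{for every }z\in\F^m. \]
So $E(X_V)$ is within $\delta+4\cdot2^{-r/4}$ of uniform. If $C$ is large enough and $k\ge\lambda^C$, this is at most $p^{-k/\lambda^C}$.

Finally, let $q=p^f$. A $k$-dimensional affine subspace of $\F_q^n$ is an $fk$-dimensional affine subspace of $\F_p^{fn}$. The case just proved gives at least $fm$ output symbols in $\F_p$, with error $p^{-fk/\lambda^C}=q^{-k/\lambda^C}$. Grouping $fm$ of them into $m$ elements of $\F_q$ completes the proof. \qed

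\end{document}
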